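\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathbb{L}^2}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dvg}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\wn}[1]{\llbracket #1\rrbracket}

\title[Navier--Stokes equations with rough transport noise]{Non-uniqueness for the 3D Navier--Stokes equations with rough transport noise, up to the Lions exponent}
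\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Navier--Stokes equations, Kraichnan noise, regularization by noise, convex integration}

\begin{document}

\begin{abstract}
We prove that no H\"older continuous transport noise, however rough or strong, restores uniqueness of finite-energy weak solutions of the 3D Navier--Stokes equations. Every divergence-free $L^2$ datum is attained by infinitely many global probabilistically strong solutions with different laws. This holds for every dissipation exponent in $[1,5/4)$, and for Kraichnan noise uniqueness holds above $5/4$. We also construct solutions with prescribed energy and ergodic stationary solutions, including in the inviscid case. As Hofmanov\'a, Lange and Pappalettera did for smooth noise, we turn the equation into a random PDE and apply convex integration. A rough noise has no flow of diffeomorphisms, and our transformation is given by a damped linear SPDE, tuned to the frequency of each perturbation.
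\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Navier--Stokes equations on $\T^3=\R^3/\Z^3$ with a transport noise that is only H\"older continuous in space:
\begin{equation}\label{eq:NS}
du+\PP\dvg(u\otimes u)\,dt+\nu(-\Delta)^\theta u\,dt+\sum_{k\ge1}\PP\big((\sigma_k\cdot\nabla)u+b_ku\big)\circ dB^k=0 .
\end{equation}
Here $\nu\ge0$ and $\theta\ge1$, the $B^k$ are independent Brownian motions, and $\PP$ is the Leray projector onto the space $\LL$ of mean-zero, divergence-free $L^2$ fields. Our standing assumption is that, for some $\alpha\in(0,1)$,
\begin{equation}\label{eq:H}
(\sigma_k)_k\in C^\alpha(\T^3;\ell^2(\R^3)),\qquad \dvg\sigma_k=0,\qquad (b_k)_k\in C^\alpha(\T^3;\ell^2(\R^{3\times3})).
\end{equation}
The main example is \emph{Kraichnan noise} of any exponent $\alpha\in(0,1)$ and any intensity. In that case $b=0$, and the $\sigma_k$ enumerate a fixed multiple of the fields
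\[
|n|^{-3/2-\alpha}\,\mathbf e_{n,i}\cos(2\pi n\cdot x),\qquad |n|^{-3/2-\alpha}\,\mathbf e_{n,i}\sin(2\pi n\cdot x),\qquad n\in\Z^3\setminus\{0\},\ i=1,2,
\]
where $\mathbf e_{n,1},\mathbf e_{n,2}$ is an orthonormal basis of $n^\perp$. The choice $b_k=(\nabla\sigma_k)^T$ gives the Lie transport noise of \cite{Ho}, with $C^{1+\alpha}$ coefficients.

As is customary for rough noise, we read \eqref{eq:NS} in It\^o form. Set
\[
G_ku=-\PP(\sigma_k\cdot\nabla u+b_ku),\qquad G_k^*\varphi=\PP(\sigma_k\cdot\nabla\varphi-b_k^T\varphi),\qquad A=\tfrac12\sum_kG_k^2 .
\]
The projector $\PP$ is bounded on $L^q(\T^3;\ell^2)$ for $1<q<\infty$. Hence $\langle Au,\varphi\rangle=\frac12\sum_k\langle G_ku,G_k^*\varphi\rangle$ is well defined for $u\in W^{1,q}$ and smooth $\varphi\in\LL$.

\begin{definition}\label{def:sol}
A solution of \eqref{eq:NS} on $I=[0,\infty)$ or $I=\R$ is a progressively measurable process $u$ whose paths are weakly continuous in $\LL$ and lie in $L^2_{loc}(I;W^{1,q})$ for some $q>1$, and which satisfies, for every smooth $\varphi\in\LL$,
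\[
d\langle u,\varphi\rangle=\big[\langle u\otimes u,\nabla\varphi\rangle-\nu\langle u,(-\Delta)^\theta\varphi\rangle+\langle Au,\varphi\rangle\big]dt+\sum_k\langle u,G_k^*\varphi\rangle\,dB^k .
\]
It is probabilistically strong if it is adapted to the augmented filtration of $B$.
\end{definition}

Smooth transport noise does not make such solutions unique \cite{HLP,Pa}. Rough noise is known to behave differently. For the 2D Euler equations it gives uniqueness for $L^p$ vorticities, far beyond the Yudovich class \cite{CM,BG}, and this contrast has been taken as a sign that roughness is what regularization by noise requires \cite{JL}. The negative results do not apply to rough noise. They rest on a stochastic flow of diffeomorphisms, whereas Kraichnan noise does not even generate a flow of maps \cite{LJR}. To our knowledge, it has remained open whether a rough noise can make finite-energy weak solutions of the 3D Navier--Stokes equations unique. We show that, under \eqref{eq:H}, it cannot:
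\begin{itemize}
\item[\emph{i})] for $\nu>0$ and $\theta<5/4$, uniqueness in law fails for every initial datum;
\item[\emph{ii})] for $\nu\ge0$, the energy can be prescribed, and there are infinitely many ergodic stationary solutions;
\item[\emph{iii})] for Kraichnan noise the exponent $5/4$ cannot be improved.
\end{itemize}

\subsection{Relaxed flow transformation and reduction to a random PDE}
Hofmanov\'a, Lange and Pappalettera \cite{HLP} remove a smooth noise by writing $u=w\circ\phi^{-1}$, where $\phi$ is the flow of the noise. The new unknown $w$ solves a PDE with random coefficients. They solve it by convex integration, with a finer approximation of $\phi$ at each stage.

Our transformation shares one feature with the map $w\mapsto w\circ\phi^{-1}$. It is linear and adapted, and it turns a process that is differentiable in time into one with exactly the martingale part required by the equation. A map with this feature exists even when there is no flow. For large $\lambda$, put
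\begin{equation}\label{eq:z}
K=\lambda^{1/2},\qquad D=K(\lambda^2-\Delta)+\nu(-\Delta)^\theta,\qquad dz+Dz\,dt=\sum_kG_k(w+z)\,dB^k,
\end{equation}
and let $\mathcal T_\lambda w=w+z$. This field is moved by the noise, and at the same time is pulled back to $w$ on the time scale $\lambda^{-5/2}$. We call $\mathcal T_\lambda$ the \emph{relaxed flow transformation}. The process $u=\mathcal T_\lambda w$ solves \eqref{eq:NS} precisely when
\[
\partial_tw+\PP\dvg(\mathcal T_\lambda w\otimes\mathcal T_\lambda w)+\nu(-\Delta)^\theta w=A\,\mathcal T_\lambda w+K(\lambda^2-\Delta)(\mathcal T_\lambda w-w),
\]
and this equation contains no stochastic differential.

The last term is the price of relaxation, and intermittency makes it affordable. Suppose $w$ has frequency $\lambda$, with $\|w\|_{L^2}\sim1$ and $\|w\|_{L^1}\sim\lambda^{-3/2}$. One expects $z$ to be smaller than $w$ by a factor $\lambda^{-1/4}$. The last term should then be the divergence of a stress of size $\lambda^{5/4}\|w\|_{L^1}\sim\lambda^{-1/4}$ in $L^1$. Lemma~\ref{lem:relax} makes this precise.

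\subsection{Main results}
Assumption \eqref{eq:H} is in force in all the statements.

\begin{thm}[Non-uniqueness for every datum]\label{thm:data}
Let $\theta\in[1,5/4)$. Let $u_0\in\LL$ if $\nu>0$, and $u_0\in\LL\cap H^2$ if $\nu=0$. Then \eqref{eq:NS} has infinitely many probabilistically strong solutions on $[0,\infty)$ with $u(0)=u_0$ and pairwise different laws. Their paths lie in $L^\infty_{loc}([0,\infty);L^2)\cap C((0,\infty);L^2)$.
\end{thm}

\begin{thm}[Prescribed energy]\label{thm:energy}
Let $\theta\in[1,5/4)$ and $\nu\ge0$. There is $\beta>0$ with the following property. Fix $0<\underline e\le\overline e$, $T>0$ and $\varkappa\in(0,1)$, and choose one of the conditions \emph{(a)}, \emph{(b)} below. To each $\overline e$-Lipschitz function $e:[0,\infty)\to[\underline e,\overline e]$ one can associate a probabilistically strong solution $u_e$ on $[0,\infty)$, with deterministic initial datum, such that
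\[
\sup_{t_0\ge0}\E\|u_e\|^2_{C^\beta([t_0,t_0+1];H^\beta)}<\infty
\]
and the chosen condition holds:
\begin{itemize}
\item[(a)] $\mathbb P\{\|u_e(t)\|_{L^2}^2=e(t)\text{ for all }t\in[t_0,t_0+T]\}\ge\varkappa$ for every $t_0\ge0$;
\item[(b)] $\E\|u_e(t)\|_{L^2}^2=e(t)$ for every $t\ge0$.
\end{itemize}
If $e_1=e_2$ on $[0,t_1]$ for some $t_1\ge0$, then $u_{e_1}=u_{e_2}$ on $[0,t_1]$ almost surely.
\end{thm}

Taking $t_1=0$ in case (b), we find data from which there start infinitely many solutions with non-increasing mean energy and different laws. This applies in particular to the Euler equations with Kraichnan noise of arbitrarily small exponent.

\begin{cor}[Non-unique ergodicity]\label{cor:stat}
Let $\theta\in[1,5/4)$, $\nu\ge0$ and $e>0$. On some filtered probability space there is a solution $(u,B)$ on $\R$ with $\E\|u(t)\|_{L^2}^2=e$ for all $t$, whose law is invariant and ergodic under the shifts $(u,B)\mapsto(u(t+\cdot),B(t+\cdot)-B(t))$.
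\end{cor}

\begin{prop}[Sharpness]\label{prop:uniq}
Let $\nu>0$ and $\theta>5/4$. Suppose that $A$ extends to a bounded operator $\LL\to H^{-2}$, as it does for Kraichnan noise. Then two solutions on $[0,\infty)$ with the same noise and the same initial datum coincide almost surely.
\end{prop}

We do not treat the endpoint $\theta=5/4$. We also make no claim about Leray--Hopf solutions, and the solutions of Theorem~\ref{thm:data} need not be strongly continuous in $L^2$ at $t=0$.

\subsection{Bibliographic discussion}
Without noise, non-uniqueness of finite-energy weak solutions is due to Buckmaster and Vicol \cite{BV}. It was extended to $\theta<5/4$ in \cite{LT,BCV}, matching the well-posedness result of Lions \cite{Li}. For additive or linear multiplicative noise see \cite{HZZ1,Ya,CDZ}, and see \cite{HZZ2} for stationary solutions with additive noise.

Convex integration with transport noise begins with \cite{HLP}, on the Euler equations. The work closest to ours is Pappalettera's \cite{Pa}, which treats $\theta=1$, $b=0$ and finitely many smooth $\sigma_k$. It produces solutions in $L^p_{loc}([0,\infty);L^2)$, $p<4$, for every $L^2$ datum, and solutions with prescribed energy up to a stopping time. Small dissipation exponents with smooth transport noise are studied in \cite{LRS}. Even for smooth noise our results add to \cite{Pa}: the energy in Theorem~\ref{thm:data} is locally bounded, the moments in Theorem~\ref{thm:energy} are uniform in time, and Lie noise, hyperviscosity and stationary solutions are covered.

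For rough noise, martingale solutions are constructed in \cite{MR} and local well-posedness in critical spaces is proved in \cite{AV}. Agresti \cite{Ag} has shown that a suitably chosen transport noise gives global smooth solutions with high probability. Theorem~\ref{thm:data} shows that such solutions are never unique among finite-energy weak solutions.

\subsection{Main novelties}
Several ingredients are borrowed. From \cite{HLP} come the construction directly on the whole time axis and the use of causality to get equal initial data; a reduction to a random PDE by a stage-dependent transformation also appears there. The building blocks are the intermittent jets of \cite{BCV}. Moment bounds in place of stopping times, and damped stochastic convolutions for additive noise, appear in \cite{CDZ,HZZ2}. Leaving the stress untouched near $t=0$ is an idea of \cite{BMS,HZZ1}. The new points are the following.
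\begin{enumerate}
\item Each perturbation is dressed by its own transformation $\mathcal T_\lambda$. The noise is not mollified, so every approximate solution has the exact martingale part, and no derivative of $\sigma_k$ is taken.
\item We need $L^1_x$ bounds for $z$, but stochastic integrals in $L^1_x$ are not controlled by the $L^2_tL^1_x$ norm of the integrand. We therefore take moments pointwise in $x$, as in the square function estimates of \cite{Kr,NVW}. We then take a supremum over time windows so short that a jet does not move by more than its own length, and integrate in space last.
\end{enumerate}

\subsection{Notation}
We write $\Delta_{-1}f$ for the mean of $f$, and $\Delta_j$, $j\ge0$, for the Littlewood--Paley blocks, with frequencies in $2^{j-1}\le|n|\le2^{j+1}$. The space $B^s_{p,\infty}$ has norm $\sup_j2^{js}\|\Delta_jf\|_{L^p}$. We let $Gf=(G_kf)_k$ and $L=A-\nu(-\Delta)^\theta$. The inverse divergence $\RR$ of \cite{DLS} is a Fourier multiplier, homogeneous of degree $-1$, with values in symmetric matrices and such that $\dvg\RR f=f-\Delta_{-1}f$. Unless stated otherwise, constants in $\lesssim$ depend only on $\nu,\theta,\alpha$ and the norms in \eqref{eq:H}.

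Time ranges over $\R$. The noise is either \emph{two-sided}, or \emph{one-sided}, meaning that $B_t=0$ for $t\le0$. In both cases we use the augmented filtration generated by its past increments. The estimates are identical in the two cases.

\section{Preliminaries and main iterative proposition}

\subsection{Parameters and norms}
Let $\theta\in[1,5/4)$ until the end of Section~\ref{sec:proof}. Fix $\eps>0$ with $1/\eps\in\N$ and
\[
\eps\le\min\{\alpha,\ 1/40,\ (5-4\theta)/8\},\qquad\text{and set}\quad m=40/\eps .
\]
Given an integer $N$, we put
\[
\lambda=N^{1/\eps},\qquad K=\lambda^{1/2},\qquad\tau=(K\lambda^2)^{-1}=\lambda^{-5/2}.
\]
We use the spaces
\[
X_p=B^{\eps/2}_{p,\infty}\quad(p=1,2),\qquad Y=B^{1+\eps/2}_{1,\infty}\cap L^{p_*},\qquad \frac1{p_*}=\frac12+\frac\eps8 .
\]
By Bernstein's inequality, $X_2\subset H^{\eps/4}\cap L^{p_*'}$, and $Y\subset W^{1,q}$ for some $q>1$. Together with \eqref{eq:diff} below, this gives
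\begin{equation}\label{eq:prod}
\|f\otimes g\|_{L^1}\lesssim\|f\|_{X_2}\|g\|_Y,\qquad\|f\otimes g\|_{X_1}\lesssim\|f\|_{X_2}\|g\|_{X_2}.
\end{equation}
For a process with values in a Banach space $E$, define
\[
\|f\|_{r;E}=\sup_{t_0\in\R}\|f\|_{L^r(\Omega;C([t_0,t_0+1];E))},\qquad
\|f\|^*_{r;E}=\sup_{t_0\in\R}\|f\|_{L^r(\Omega;C^{1/m}([t_0,t_0+1];E))}.
\]
We omit $E$ for scalar processes. For a random field $f(t,x)$ with values in a separable Hilbert space, and $p\in\{1,2\}$, the \emph{window norms} are
\[
\wn f_p=\sup_J\Big\|\operatorname*{ess\,sup}_{t\in J}\|f(t,x)\|_{L^m(\Omega)}\Big\|_{L^p_x},\qquad
\wn f_{s,p}=\sup_{j\ge-1}2^{js}\wn{\Delta_jf}_p ,
\]
where $J$ runs over the intervals of length $\tau$. These norms are complete, and $\wn f_{s,1}\le\wn f_{s,2}$. Their other properties are collected in Lemma~\ref{lem:besov}.

\subsection{The relaxed flow}
\begin{lem}\label{lem:relax}
Let $N$ be sufficiently large, and let $w$ be a progressively measurable $\LL$-valued process with $\wn w_{1+\eps,2}<\infty$. Then \eqref{eq:z} has an adapted $\LL$-valued solution $z$ on $\R$ such that, for $p=1,2$,
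\begin{align}
\|z\|^*_{m;X_p}&\lesssim N\lambda^{-1/4}\wn w_{\eps,p},\label{eq:z1}\\
\|z\|^*_{m;B^{1+\eps/2}_{p,\infty}}&\lesssim N\lambda^{-1/4}\wn w_{1+\eps,p},\label{eq:z2}\\
\|\RR K(\lambda^2-\Delta)z\|^*_{m;X_p}&\lesssim N\lambda^{1/4}\big(\lambda\wn w_{\eps,p}+\wn w_{1+\eps,p}\big).\label{eq:z3}
\end{align}
The map $w\mapsto z$ is linear, and $z=0$ on $(-\infty,t]$ whenever $w=0$ there. For one-sided noise, $z=0$ on $(-\infty,0]$. For two-sided noise, the map commutes with time shifts.
\end{lem}

\begin{proof}
\emph{Step 1. The stochastic convolution.} For a progressively measurable $g=(g_k)_k$ with zero spatial mean, let
\[
Zg(t)=\sum_k\int_{-\infty}^te^{-(t-t')D}g_k(t')\,dB^k_{t'},\qquad
\mathfrak z_j=K^{-1/2}(\lambda+2^j)^{-1}\wn{\Delta_jg}_p\quad(j\ge0).
\]
We claim that for every interval $J$ of length $\tau$,
\begin{equation}\label{eq:block}
\Big\|\sup_{t\in J}\|\Delta_jZg(t,x)\|_{L^m(\Omega)}\Big\|_{L^p_x}\lesssim\mathfrak z_j .
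\end{equation}
Multiply the symbol of $e^{-\varsigma D}$ by a smooth cutoff of the annulus $2^{j-2}\le|n|\le2^{j+2}$ that equals one on the frequencies of $\Delta_j$. In the variable $2^{-j}n$, the derivatives of order at most four of the product are $\lesssim e^{-\varsigma/\tau-cK4^j\varsigma}$, with $c>0$ absolute. So on the range of $\Delta_j$ the operator $e^{-\varsigma D}$ is the convolution over $\R^3$ with a kernel bounded by
\[
Ce^{-\varsigma/\tau-cK4^j\varsigma}\,\Phi_j(y),\qquad\Phi_j(y)=2^{3j}(1+2^j|y|)^{-4}.
\]
For $i\ge0$ let $F_i(x)=\operatorname{ess\,sup}_{t'\in J-i\tau}\|\Delta_jg(t',x)\|_{L^m(\Omega;\ell^2)}$, so that $\|F_i\|_{L^p}\le\wn{\Delta_jg}_p$. If $t\in J$, $t'\in J-i\tau$ and $\varsigma=t-t'\ge0$, then $\varsigma\ge(i-1)\tau$. Hence, for $t\in J$ and almost every $t'\le t$,
\[
\|(e^{-\varsigma D}\Delta_jg(t'))(x)\|_{L^m(\Omega;\ell^2)}\lesssim e^{-\varsigma/(2\tau)-cK4^j\varsigma}\sum_{i\ge0}e^{-i/2}(\Phi_j*F_i)(x).
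\]
At fixed $(t,x)$, the Burkholder--Davis--Gundy and Minkowski inequalities give
\[
\|\Delta_jZg(t,x)\|_{L^m(\Omega)}\lesssim(\tau^{-1}+K4^j)^{-1/2}\sum_{i\ge0}e^{-i/2}(\Phi_j*F_i)(x).
\]
The right-hand side does not depend on $t\in J$. Since $\|\Phi_j\|_{L^1}\lesssim1$ and $\tau^{-1}=K\lambda^2$, we obtain \eqref{eq:block}.

\emph{Step 2. Solving the equation.} By \eqref{eq:block}, $\wn{Zg}_{s+1,p}\lesssim K^{-1/2}\wn g_{s,p}$. By Lemma~\ref{lem:besov}, the operator $ZG$ therefore has norm $\lesssim K^{-1/2}$ for each of $\wn\cdot_{\eps,p}$ and $\wn\cdot_{1+\eps,p}$, $p=1,2$. For large $N$ the series $z=\sum_{n\ge1}(ZG)^nw$ converges in these norms. Its sum satisfies $z=Zg$ with $g=G(w+z)$, which is \eqref{eq:z}, and it has the structural properties in the statement. Moreover,
\begin{equation}\label{eq:g}
\wn{\Delta_jg}_p\lesssim\min\big\{2^{j(1-\eps)}\wn w_{\eps,p},\ 2^{-j\eps}\wn w_{1+\eps,p}\big\}.
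\end{equation}

\emph{Step 3. Pathwise bounds.} We have
\[
\Delta_jz(t)-\Delta_jz(t')=-\int_{t'}^tD\Delta_jz\,dt''+\sum_k\int_{t'}^t\Delta_jg_k\,dB^k .
\]
Let $d_j=\lambda^{5/2}2^{3j}\ge\tau^{-1}$. Then $\wn{D\Delta_jz}_p\lesssim d_j\mathfrak z_j$ and $\wn{\Delta_jg}_p\lesssim d_j^{1/2}\mathfrak z_j$. If $|t-t'|\le1/d_j$, then $t$ and $t'$ lie in a common window, and the norm of the increment in $L^p(\T^3;L^m(\Omega))$ is $\lesssim(d_j|t-t'|)^{1/2}\mathfrak z_j$. For all $t,t'$ it is $\lesssim\mathfrak z_j$, by \eqref{eq:block}. Since $m\ge p$, this norm dominates that of $L^m(\Omega;L^p)$. Thus
\[
\E\|\Delta_jz(t)-\Delta_jz(t')\|_{L^p}^m\lesssim\mathfrak z_j^m\,(d_j|t-t'|)^3 .
\]
Kolmogorov's criterion and $m=40/\eps$ yield
\[
\|\Delta_jz\|^*_{m;L^p}\lesssim d_j^{3/m}\mathfrak z_j\le N2^{j\eps/4}\mathfrak z_j .
\]
Finally, \eqref{eq:g} gives
\begin{gather*}
\mathfrak z_j\lesssim\lambda^{-1/4}\min\big\{2^{-j\eps}\wn w_{\eps,p},\ 2^{-j(1+\eps)}\wn w_{1+\eps,p}\big\},\\
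2^{-j}K(\lambda^2+4^j)\,\mathfrak z_j\lesssim\lambda^{1/4}2^{-j\eps}\big(\lambda\wn w_{\eps,p}+\wn w_{1+\eps,p}\big).
\end{gather*}
Summing over $j$ proves \eqref{eq:z1}--\eqref{eq:z3}.
\end{proof}

\subsection{Main proposition}
A \emph{subsolution} is an adapted pair $(u,R)$, with $u$ taking values in $\LL$ and $R$ symmetric, which satisfies
\[
du+[\PP\dvg(u\otimes u)-Lu]\,dt-\sum_kG_ku\,dB^k=\PP\dvg R\,dt
\]
in the weak sense of Definition~\ref{def:sol}. The next proposition cancels a given stress $S$ while injecting a given energy $\gamma$.

\begin{prop}\label{prop:it}
There are constants $\kappa>0$, $C_*$ and $N_*$ with the following property. Let $N\ge N_*$ be an integer and $t_*\in[-\infty,\infty)$. Let $S$ be an adapted symmetric matrix field and $\gamma\ge0$ an adapted scalar process, both vanishing for $t\le t_*$, with
\begin{equation}\label{eq:hyp}
\|S\|^*_{m/2;X_1}+\|\gamma\|^*_{m/2}\le N^\kappa .
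\end{equation}
Then there are a subsolution $(v,S'-S)$ on $\R$ and a process $\zeta\ge0$ such that $v$ and $S'$ vanish for $t\le t_*-N^{-\kappa}$, and
\begin{gather}
\|v\|^*_{m;X_2}+\|S'\|^*_{m/2;X_1}\le N^{10/\eps},\label{eq:big}\\
\|v\|_{m;Y}+\|S'\|_{m/4;L^1}+\|\zeta\|_{m/4}\le N^{-3\kappa},\label{eq:small}\\
\big|\|v(t)\|_{L^2}^2-\gamma(t)\big|\le C_*\|S(t)\|_{L^1}+\zeta(t)\qquad\text{for all }t.\label{eq:en}
\end{gather}
For fixed $N$ and $t_*$, the restriction of $(v,S')$ to $(-\infty,t]$ is determined by those of $S$, $\gamma$ and the noise. If the noise is two-sided and $t_*=-\infty$, the construction commutes with integer time shifts.
\end{prop}

If $(u,R)$ is a subsolution, then so is
\begin{equation}\label{eq:update}
\big(u+v,\ R-S+S'+u\otimes v+v\otimes u\big).
\end{equation}
We first deduce the main results from the proposition.

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
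\emph{Step 1. Iteration.} Take one-sided noise and set $e(t)=e(0)$ for $t<0$. Fix an integer $h\ge50/(\eps\kappa)$, and let $N_n=N_0^{h^n}$ and $\delta_n=N_{n-1}^{-\kappa}$. The integer $N_0$ will be large, depending on $\underline e,\overline e,T,\varkappa$ but not otherwise on $e$. In this proof implicit constants do not depend on $N_0$ or $n$. Starting from $(u_1,R_1)=(0,0)$, we construct subsolutions with
\begin{equation}\label{eq:ind}
\big(\|u_n\|^*_{m;X_2}\big)^2+\|R_n\|^*_{m/2;X_1}\le N_n^{\kappa/2},\qquad\|R_n\|_{m/4;L^1}\le\delta_n^2 .
\end{equation}
Let $\mathcal E_n(t)=\|u_n(t)\|_{L^2}^2$ in case (a), and $\mathcal E_n(t)=\E\|u_n(t)\|_{L^2}^2$ in case (b). Set $\gamma_n=(e-\delta_n-\mathcal E_n)_+$. Then $\|\gamma_n\|^*_{m/2}\lesssim\overline e+N_n^{\kappa/2}$, so \eqref{eq:hyp} holds for $(S,\gamma,N)=(R_n,\gamma_n,N_n)$.

Apply Proposition~\ref{prop:it} with $t_*=-\infty$, call the output $(v_n,S_n',\zeta_n)$, and define $(u_{n+1},R_{n+1})$ by \eqref{eq:update}. By \eqref{eq:prod} and \eqref{eq:small},
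\[
\|u_n\otimes v_n\|_{m/2;L^1}+\|S_n'\|_{m/4;L^1}\lesssim N_n^{-11\kappa/4}.
\]
This gives the second bound in \eqref{eq:ind} at level $n+1$. By \eqref{eq:prod} and \eqref{eq:big}, the left-hand side of the first bound at level $n+1$ is $\lesssim N_n^{20/\eps}$, while $N_{n+1}^{\kappa/2}\ge N_n^{25/\eps}$. So \eqref{eq:ind} propagates.

\emph{Step 2. Convergence.} Expanding $\|u_n+v_n\|_{L^2}^2$ and using \eqref{eq:en}, we get in both cases
\begin{equation}\label{eq:rec}
\mathcal E_{n+1}=\max\{\mathcal E_n,\,e-\delta_n\}+\mathfrak r_n,\qquad\|\mathfrak r_n\|_{m/4}\lesssim\delta_n^2 .
\end{equation}
In particular $\gamma_{n+1}\le\delta_n+|\mathfrak r_n|$, and \eqref{eq:en} gives $\|v_{n+1}\|_{m/2;L^2}\lesssim\delta_n^{1/2}$. On the other hand $\|v_{n+1}\|^*_{m;X_2}\le\delta_n^{-h'}$, with $h'=10h^2/(\eps\kappa)$.

Choose $\vartheta>0$ with $\vartheta h'<(1-\vartheta)/2$, and let $\beta=\vartheta/m$. By interpolation, $\sum_nv_n$ converges in $L^{m/2}(\Omega;C^\beta([t_0,t_0+1];H^\beta))$, uniformly in $t_0$. By \eqref{eq:small} it also converges in the norm $\|\cdot\|_{m;Y}$. Since $R_n\to0$, every term of the weak formulation passes to the limit, and $u_e=\sum_nv_n$ is a solution.

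\emph{Step 3. Energy.} Suppose that $|\mathfrak r_n(t)|\le\delta_n/2$ for all $n$ at some time $t$. For large $N_0$ we have $\delta_1\le\underline e$ and $\delta_{n+1}\le\delta_n/2$. Induction in \eqref{eq:rec} then gives
\[
\mathcal E_n(t)\le e(t)-\delta_n,\qquad\mathcal E_{n+1}(t)=e(t)-\delta_n+\mathfrak r_n(t).
\]
Hence $\mathcal E_n(t)\to e(t)$. In case (b), $\mathfrak r_n$ is deterministic, and the supposition holds for all $t$ if $N_0$ is large. In case (a), by Markov's inequality, it fails somewhere on $[t_0,t_0+T]$ with probability $\lesssim(T+1)\sum_n\delta_n$. This is at most $1-\varkappa$ for large $N_0$.

\emph{Step 4. Causality.} For $t\le0$ the whole construction is deterministic. The numbers $N_n$ are the same for all admissible $e$. By induction, $(u_n,R_n)$ on $(-\infty,t_1]$ depends on $e$ only through its restriction to $[0,t_1]$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stat}]
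Run the previous construction in case (b), with two-sided noise and constant $e$. Let $\Theta$ be the shift of the Brownian increments by one unit of time. By induction $u_n(t+1)=u_n(t)\circ\Theta$, so the limit $u$ has the same property. Let $U$ be uniform on $[0,1)$ and independent of $B$, and put
\[
\tilde u=u(\cdot+U),\qquad\tilde B=B(\cdot+U)-B(U).
\]
Conditioning on $U$ shows that $\tilde B$ is a two-sided Brownian motion and that $\tilde u$ is a solution, for the filtration generated by $U$ and the past increments of $\tilde B$. Also $\E\|\tilde u(t)\|_{L^2}^2=e$. The shift flow of $(\tilde u,\tilde B)$ is a factor of the suspension flow of $\Theta$ with roof one. That flow is measure preserving and ergodic, because $\Theta$ is a Bernoulli shift.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:data}]
Take one-sided noise.

\emph{Step 1. A first subsolution.} We find a subsolution on $[0,\infty)$ with $u_1(0)=u_0$, with paths of $u_1$ in $L^2_{loc}H^1$, and such that for all $T$
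\begin{equation}\label{eq:mom}
u_1\in L^m(\Omega;C([0,T];L^2)),\qquad R_1\in L^{m/2}(\Omega;C([0,T];L^1)).
\end{equation}
If $\nu=0$, apply Lemma~\ref{lem:relax} to $w\equiv u_0$, with some fixed large $N$. Take $u_1=u_0+z$ and $R_1=u_1\otimes u_1-\RR[Au_1+K(\lambda^2-\Delta)z]$. The required bounds follow from Lemmas~\ref{lem:relax} and~\ref{lem:besov}.

If $\nu>0$, let $V=\LL\cap H^\theta$. The operators $L:V\to V^*$ and $G:V\to\ell^2(\LL)$ are bounded. Since $G_k+G_k^*=-\PP(b_k+b_k^T)$, for $f\in V$ we have
\[
2\langle Lf,f\rangle+\sum_k\|G_kf\|_{L^2}^2\le C\|f\|_{H^1}\|f\|_{L^2}-2\nu\|(-\Delta)^{\theta/2}f\|_{L^2}^2\le C'\|f\|_{L^2}^2-c\|f\|_V^2 .
\]
Under these conditions the linear equation $du_1=Lu_1dt+\sum_kG_ku_1dB^k$, $u_1(0)=u_0$, has a unique solution in $L^2(\Omega;C([0,T];\LL)\cap L^2(0,T;V))$, and It\^o's formula holds for $\|u_1\|_{L^2}^2$ \cite[Theorems 4.2.4 and 4.2.5]{LR}. The martingale term in that formula is $-2\sum_k\langle b_ku_1,u_1\rangle dB^k$. So the Burkholder--Davis--Gundy and Gr\"onwall inequalities give all moments of $\sup_{[0,T]}\|u_1\|_{L^2}$. Take $R_1=u_1\otimes u_1$.

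\emph{Step 2. Iteration.} For $n\ge1$ choose Lipschitz functions $\eta_n:\R\to[0,1]$, equal to one on $[2^{1-n},n]$ and supported in $[2^{-n},n+1]$. Fix a parameter $\mathsf e\ge0$, and set $\gamma_1=\mathsf e\eta_1$ and $\gamma_n=0$ for $n\ge2$.

Suppose that $(u_n,R_n)$ satisfies \eqref{eq:mom}. Mollify $\eta_nR_n$ in space, and in time using only the past. By dominated convergence we obtain an adapted $S_n$, vanishing for $t\le2^{-n}$, with
\[
\|S_n\|^*_{m/2;X_1}<\infty,\qquad\|S_n-\eta_nR_n\|_{m/2;L^1}\le4^{-n}.
\]
Apply Proposition~\ref{prop:it} to $(S_n,\gamma_n)$ with $t_*=2^{-n}$, taking $N$ so large that \eqref{eq:hyp} holds and $N^{-\kappa}\le4^{-n}$. Then $v_n(0)=0$. The subsolution \eqref{eq:update} satisfies \eqref{eq:mom} and has stress
\[
R_{n+1}=(1-\eta_n)R_n+F_n,\qquad F_n=\eta_nR_n-S_n+S_n'+u_n\otimes v_n+v_n\otimes u_n .
\]
For any spatial mollification $\bar u$ of $u_n$,
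\[
\|u_n\otimes v_n\|_{L^1}\le\|u_n-\bar u\|_{L^2}\|v_n\|_{L^2}+\|\bar u\|_{L^\infty}\|v_n\|_{L^1}.
\]
By \eqref{eq:en}, $\|v_n\|_{m/2;L^2}$ is bounded uniformly in $N$, and by \eqref{eq:small}, $\|v_n\|_{m;L^1}\to0$ as $N\to\infty$. Choosing first $\bar u$ and then $N$, we can arrange that
\[
\E\sup_{[0,n]}\|F_n\|_{L^1}\le3\cdot4^{-n}.
\]

\emph{Step 3. Convergence.} Since $\eta_{n+1}=1$ on the support of $\eta_n$, induction gives
\begin{align*}
R_{n+1}&=(1-\eta_n)(R_1+F_1+\dots+F_{n-1})+F_n,\\
\eta_nR_n&=(\eta_n-\eta_{n-1})(R_1+F_1+\dots+F_{n-2})+\eta_nF_{n-1}\qquad(n\ge2).
\end{align*}
Fix $T\ge1$. The quantity $W_T=\sup_{[0,T]}\|R_1\|_{L^1}+\sum_n\sup_{[0,T]}\|F_n\|_{L^1}$ is almost surely finite. So $R_n(t)\to0$ in $L^1$ for $t\in(0,T]$, boundedly. By \eqref{eq:en}, for $n\ge2$ and $t\le T$,
\begin{equation}\label{eq:vn}
\|v_n(t)\|_{L^2}\lesssim(\eta_n-\eta_{n-1})(t)^{1/2}\,W_T^{1/2}+o_n,
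\end{equation}
where $o_n^2=\sup_{[0,T]}(\|F_{n-1}\|_{L^1}+\|S_n-\eta_nR_n\|_{L^1}+\zeta_n)$. For $n\ge T+1$ we have $\E o_n\lesssim2^{-n}$, so $\sum_no_n<\infty$ almost surely.

The function $\eta_n-\eta_{n-1}$ vanishes outside $(2^{-n},2^{2-n})\cup(n-1,n+1)$, and each $t$ lies in at most four of these sets. Therefore, almost surely, $\sum_nv_n$ has bounded partial sums in $C([0,T];L^2)$ and converges in $C([1/T,T];L^2)$. By \eqref{eq:small} it also converges in $C([0,T];Y)$. By dominated convergence, in probability for the stochastic integrals, $u=u_1+\sum_nv_n$ is a solution with $u(0)=u_0$ and the stated regularity.

\emph{Step 4. Different laws.} At $t=1$ the first term in \eqref{eq:vn} vanishes for every $n\ge2$. Hence $\sum_{n\ge2}\E\|v_n(1)\|_{L^2}\lesssim1$. Together with \eqref{eq:en} for $v_1$, this gives
\[
\big|\E\|u(1)\|_{L^2}-\mathsf e^{1/2}\big|\le C,
\]
with $C$ independent of $\mathsf e$. Letting $\mathsf e\to\infty$ produces infinitely many laws.
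\end{proof}

\section{Convex integration scheme}\label{sec:scheme}

Let $S,\gamma,N,t_*$ be as in Proposition~\ref{prop:it}. Throughout, $N$ is taken sufficiently large.

\subsection{Choice of parameters}
Let $d\ge9$ be the absolute constant found in \eqref{eq:a} below. We set
\begin{gather*}
\kappa=\frac1{500\,dm},\qquad\ell=N^{-5\kappa m},\qquad Q=\ell^{-d}=N^{1/100},\\
r_\perp=\frac N\lambda,\qquad r_\parallel=\frac{N^3}\lambda,\qquad M=(r_\perp^2r_\parallel)^{-1/2}=\lambda^{3/2}N^{-5/2}.
\end{gather*}
Let $\mu$ be the least element of $\sqrt2\,\N$ with $\mu\ge NM$. Note that $\lambda\ge N^{40}$ and $M\ge\lambda$.

\subsection{The energy pumping term and the amplitudes}
We first truncate, so that the amplitudes obey deterministic bounds:
\[
\tilde S(t)=S(t)\min\{1,(\ell\|S(t)\|_{L^1})^{-1}\},\qquad\tilde\gamma=\min\{\gamma,\ell^{-1}\}.
\]
Let $S_\ell$ and $\gamma_\ell$ be their convolutions with a nonnegative mollifier at scale $\ell$, supported in $\{0<t<\ell,\ |x|<\ell\}$. They are adapted and vanish for $t\le t_*$. Let $\chi(t)\in[0,1]$ be a smooth cutoff at scale $\ell$, with $\chi=0$ for $t\le t_*-\ell$ and $\chi=1$ for $t\ge t_*$. If $t_*=-\infty$, take $\chi\equiv1$.

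Let $\Xi$ consist of the six unit vectors $(\mathbf e_i\pm\mathbf e_j)/\sqrt2$, $i<j$. The matrices $\xi\otimes\xi$, $\xi\in\Xi$, form a basis of the symmetric matrices, and their sum is $2\,\mathrm{Id}$. Thus every symmetric $R$ equals $\sum_\xi\Gamma_\xi(R)\,\xi\otimes\xi$, with $\Gamma_\xi$ linear and $\Gamma_\xi(\mathrm{Id})=1/2$. Fix $C_0\ge1$ with $|\Gamma_\xi(R)|\le C_0|R|/4$, and define
\[
\rho=C_0\sqrt{\ell^2+|S_\ell|^2}+\tfrac13\gamma_\ell,\qquad a_\xi=\chi\sqrt{\rho/2-\Gamma_\xi(S_\ell)} .
\]
Since $\chi=1$ wherever $S_\ell$ or $\gamma_\ell$ is nonzero,
\begin{equation}\label{eq:geom}
\sum_\xi a_\xi^2\,\xi\otimes\xi=\chi^2\rho\,\mathrm{Id}-S_\ell,\qquad
\Big|\sum_\xi\int_{\T^3}a_\xi^2-\gamma_\ell\Big|\lesssim\|S_\ell\|_{L^1}+\ell .
\end{equation}
The derivatives of order at most five of $S_\ell$, $\gamma_\ell$ and $\chi$ are $\lesssim\ell^{-9}$. The arguments of the two square roots are at least $\ell^2$ and $\ell/4$. By the chain rule there is an absolute constant $d\ge9$ such that, for every $\omega$,
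\begin{equation}\label{eq:a}
\|a_\xi\|_{C^5(\R\times\T^3)}\lesssim\ell^{-d}=Q .
\end{equation}

\subsection{Intermittent jets}
Complete each $\xi\in\Xi$ to a positively oriented orthonormal frame $(\xi,\xi',\xi'')$. Choose points $x_\xi$ so that the six closed curves $x_\xi+\R\xi\subset\T^3$ are pairwise disjoint; a generic choice works. Fix $\psi\in C_c^\infty(\R^3)$, supported in the unit ball, with $\int(\partial_2\psi)^2=1$. With $y_n=N(x-\mu t\xi)-x_\xi-n$, define
\[
H_\xi(t,x)=\frac M\lambda\sum_{n\in\Z^3}\psi\Big(\frac{y_n\cdot\xi}{r_\parallel},\frac{y_n\cdot\xi'}{r_\perp},\frac{y_n\cdot\xi''}{r_\perp}\Big),\qquad f_\xi=\xi'\cdot\nabla H_\xi .
\]
These functions are deterministic, $1/N$-periodic in $x$, and $1$-periodic in $t$, because $\mu\xi\in\Z^3$. For large $N$, their supports for different $\xi$ are disjoint. Moreover,
\begin{equation}\label{eq:jet}
\int_{\T^3}f_\xi^2=1,\qquad\partial_tH_\xi=-\mu\,\xi\cdot\nabla H_\xi,\qquad
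|\nabla^k(\xi\cdot\nabla)^iH_\xi|\lesssim M\lambda^{k-1}\Big(\frac\lambda{N^2}\Big)^i .
\end{equation}
A time derivative therefore costs a factor $\mu\lambda N^{-2}\lesssim M\lambda/N\le\lambda^{5/2}$.

During a time $\tau$, the variable $y_n$ moves in the direction $\xi$ by $N\mu\tau\lesssim\lambda^{-1}\le r_\parallel$. So for each interval $J$ of length $\tau$ there is a deterministic set $O_J\subset\T^3$ with
\begin{equation}\label{eq:supp}
|O_J|\lesssim r_\perp^2r_\parallel=M^{-2},\qquad\operatorname{supp}H_\xi(t)\subset O_J\quad\text{for all }t\in J,\ \xi\in\Xi .
\end{equation}

\subsection{The perturbation}
Let $w=w_o+w_c+w_\mu$, where
\[
w_o=\sum_\xi a_\xi f_\xi\,\xi,\qquad
w_c=\sum_\xi\big[H_\xi\nabla a_\xi\times\xi''-a_\xi(\xi\cdot\nabla H_\xi)\xi'\big],\qquad
w_\mu=\frac1\mu\sum_\xi\PP(a_\xi^2f_\xi^2\,\xi).
\]
Since $w_o+w_c=\sum_\xi\curl(a_\xi H_\xi\xi'')$, the process $w$ takes values in $\LL$. It is smooth and adapted. We shall see in \eqref{eq:wn} that Lemma~\ref{lem:relax} applies to it, and we set
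\[
v=\mathcal T_\lambda w=w+z .
\]

\subsection{The new Reynolds stress}
By \eqref{eq:z}, the pair $(v,S'-S)$ is a subsolution exactly when
\begin{equation}\label{eq:need}
\PP\dvg S'=\partial_tw+\nu(-\Delta)^\theta w+\PP\dvg(v\otimes v+S)-Av-K(\lambda^2-\Delta)z .
\end{equation}
By \eqref{eq:geom} and the disjointness of the supports,
\[
w_o\otimes w_o+S_\ell=\chi^2\rho\,\mathrm{Id}+\sum_\xi a_\xi^2(f_\xi^2-1)\,\xi\otimes\xi .
\]
By \eqref{eq:jet}, $a_\xi^2\,\xi\cdot\nabla f_\xi^2=-\mu^{-1}\partial_t(a_\xi^2f_\xi^2)+\mu^{-1}f_\xi^2\partial_ta_\xi^2$. Hence
\[
\partial_tw_\mu+\PP\dvg(w_o\otimes w_o+S_\ell)=\PP\sum_\xi\big[(f_\xi^2-1)\,\xi\cdot\nabla a_\xi^2+\mu^{-1}f_\xi^2\partial_ta_\xi^2\big]\xi .
\]
Thus \eqref{eq:need} holds if $S'$ is the sum of the five symmetric fields
\begin{align*}
S^{noise}&=-\RR\big[Av+K(\lambda^2-\Delta)z\big],\\
S^{moll}&=S-S_\ell,\\
S^{osc}&=\RR\sum_\xi\big[(f_\xi^2-1)\,\xi\cdot\nabla a_\xi^2+\mu^{-1}f_\xi^2\partial_ta_\xi^2\big]\xi,\\
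S^{lin}&=\RR\big[\partial_t(w_o+w_c)+\nu(-\Delta)^\theta w\big],\\
S^{corr}&=v\otimes v-w_o\otimes w_o .
\end{align*}

\section{Iterative estimates}\label{sec:est}

Bounds stated without a norm in $\Omega$ hold for every $t$ and $\omega$.

\subsection{Estimate on the velocity}
By \eqref{eq:a}--\eqref{eq:supp} and $QM\le\mu$, for $k\le2$ and $t\in J$,
\[
|\nabla^kw_o|+|\nabla^kw_c|+\mu^{-1}|\nabla^k(a_\xi^2f_\xi^2)|\lesssim QM\lambda^k\,\mathbf 1_{O_J}.
\]
The right-hand side depends neither on $\omega$ nor on $t\in J$. Since $\PP$ is bounded on each block, for $p=1,2$ we get
\begin{equation}\label{eq:wj}
\wn{\Delta_jw}_p+\|\Delta_jw(t)\|_{L^p}\lesssim QM^{1-2/p}\min\{1,4^{-j}\lambda^2\}.
\end{equation}
Consequently,
\begin{equation}\label{eq:wn}
\wn w_{s,p}+\|w(t)\|_{B^s_{p,\infty}}\lesssim QM^{1-2/p}\lambda^s\qquad(0\le s\le2).
\end{equation}
The same bounds hold for $w_o$ and $w_c$ separately. They also hold for the first two time derivatives, with an additional factor $\lambda^{5/2}$ for each derivative.

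Insert \eqref{eq:wn} in Lemma~\ref{lem:relax}, and use $\lambda^\eps=N$ and $M^{-1}=\lambda^{-3/2}N^{5/2}$. We find
\begin{equation}\label{eq:zall}
\|z\|^*_{m;X_2}+\|z\|^*_{m;B^{1+\eps/2}_{1,\infty}}+\|\RR K(\lambda^2-\Delta)z\|^*_{m;X_1}\lesssim QN^{9/2}\lambda^{-1/4}\le N^{-5}.
\end{equation}
By \eqref{eq:wn} we also have $\|w(t)\|_{B^{1+\eps/2}_{1,\infty}}\lesssim QN^{7/2}\lambda^{-1/2}\le N^{-5}$. Therefore
\begin{equation}\label{eq:v1}
\|v\|_{m;B^{1+\eps/2}_{1,\infty}}\lesssim N^{-5}.
\end{equation}
Next, \eqref{eq:a}--\eqref{eq:supp} give
\[
\|w_o\|_{L^p}\lesssim QM^{1-2/p},\qquad\|w_c\|_{L^2}\lesssim QN^{-2},\qquad\|w_\mu\|_{L^2}\lesssim Q^2M/\mu\le Q^2/N .
\]
Hence
\begin{equation}\label{eq:v2}
\|v-w_o\|_{m;L^2}\lesssim Q^2/N .
\end{equation}
Since $M^{1-2/p_*}=M^{-\eps/4}\le N^{-1/4}$, we conclude that
\begin{equation}\label{eq:vY}
\|v\|_{m;Y}\lesssim N^{-1/5}.
\end{equation}

\subsection{Estimate on the noise error}
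By Lemma~\ref{lem:besov}, $\RR A$ is bounded from $B^{1+\eps/2}_{1,\infty}$ to $X_1\subset L^1$. So \eqref{eq:zall} and \eqref{eq:v1} give
\[
\|S^{noise}\|_{m;L^1}\lesssim N^{-5}.
\]

\subsection{Estimate on the mollification error}
We have $\|S(t)-\tilde S(t)\|_{L^1}\le\ell\|S(t)\|_{L^1}^2$ and $|\gamma-\tilde\gamma|\le\ell\gamma^2$. The mollification of $S$ itself differs from $S$ in $L^1$ by at most $C\ell^{1/m}$ times its $C^{1/m}_tX_1$ norm, because $\eps/2\ge1/m$. The same applies to $\gamma$. By \eqref{eq:hyp},
\begin{equation}\label{eq:moll}
\|S^{moll}\|_{m/4;L^1}+\|\gamma-\gamma_\ell\|_{m/4}\lesssim\ell^{1/m}N^\kappa+\ell N^{2\kappa}\lesssim N^{-4\kappa}.
\end{equation}

\subsection{Estimate on the oscillation error}
The function $f_\xi^2-1$ is $1/N$-periodic, has zero mean, and has $L^1$ norm at most $2$. The operator $\nabla\Delta^{-1}$ is bounded on $L^1(\T^3)$, so by scaling
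\begin{equation}\label{eq:V}
f_\xi^2-1=\dvg V_\xi,\qquad\|V_\xi\|_{L^1}\lesssim N^{-1}.
\end{equation}
Let $g=\xi\cdot\nabla a_\xi^2$, so that $\|g\|_{C^1}\lesssim Q^2$. From $g(f_\xi^2-1)=\dvg(gV_\xi)-\nabla g\cdot V_\xi$ and the direct $L^1$ bound we obtain
\[
\|\Delta_j\RR(g(f_\xi^2-1)\xi)\|_{L^1}\lesssim Q^2\min\{N^{-1},2^{-j}\}.
\]
Sum over $j$, and use the boundedness of $\RR$ on $L^1$ for the remaining term. This gives
\[
\|S^{osc}\|_{L^1}\lesssim Q^2N^{-1}\log N+Q^2\mu^{-1}\lesssim N^{-1/2}.
\]

\subsection{Estimate on the linear and corrector errors}
For $k=0,1$, the bounds \eqref{eq:a}--\eqref{eq:supp} give
\[
\|\nabla^k\partial_t(a_\xi H_\xi)\|_{L^1}\lesssim Q\cdot\frac M\lambda\cdot\frac{M\lambda}N\cdot\lambda^kM^{-2}=\frac{Q\lambda^k}N .
\]
The multiplier $\RR\curl$ has degree zero. Hence
\[
\|\RR\partial_t(w_o+w_c)\|_{L^1}\lesssim\frac QN\sum_{j\ge0}\min\{1,2^{-j}\lambda\}\lesssim\frac{Q\log\lambda}N .
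\]
By \eqref{eq:wj} and $2\theta-5/2\le-4\eps$,
\[
\|\RR(-\Delta)^\theta w\|_{L^1}\lesssim\frac QM\sum_{j\ge0}2^{j(2\theta-1)}\min\{1,4^{-j}\lambda^2\}\lesssim QN^{5/2}\lambda^{2\theta-5/2}\le QN^{-3/2}.
\]
Thus $\|S^{lin}\|_{L^1}\lesssim N^{-1/2}$. Finally, \eqref{eq:v2} and $\|w_o\|_{L^2}\lesssim Q$ give
\begin{equation}\label{eq:corr}
\|S^{corr}\|_{m/2;L^1}\lesssim Q^3/N\le N^{-1/2}.
\end{equation}

\subsection{Estimate on the energy}
By the disjointness of the supports and \eqref{eq:V},
\[
\|v\|_{L^2}^2=\int_{\T^3}\operatorname{tr}S^{corr}+\sum_\xi\int_{\T^3}a_\xi^2-\sum_\xi\int_{\T^3}\nabla a_\xi^2\cdot V_\xi .
\]
Together with \eqref{eq:geom}, this proves \eqref{eq:en} with an absolute constant $C_*$ and
\[
\zeta=C\big(\|S^{moll}\|_{L^1}+|\gamma-\gamma_\ell|+\|S^{corr}\|_{L^1}+\ell+Q^2/N\big).
\]
By \eqref{eq:moll} and \eqref{eq:corr}, $\|\zeta\|_{m/4}\lesssim N^{-4\kappa}$.

\section{Proof of Proposition~\ref{prop:it}}\label{sec:proof}

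We showed in Section~\ref{sec:scheme} that $(v,S'-S)$ is a subsolution, and \eqref{eq:en} has just been proved. By \eqref{eq:vY} and the other bounds of Section~\ref{sec:est}, the left-hand side of \eqref{eq:small} is $\lesssim N^{-4\kappa}$. So \eqref{eq:small} holds for $N\ge N_*$.

For \eqref{eq:big} crude bounds are enough. By \eqref{eq:wn}, its version for $\partial_tw$, and \eqref{eq:zall},
\[
\|v\|^*_{m;X_2}+\|w_o\|^*_{m;X_2}+\|v\|^*_{m;B^{1+\eps/2}_{1,\infty}}\lesssim\lambda^3 .
\]
With \eqref{eq:prod}, \eqref{eq:zall} and Lemma~\ref{lem:besov}, this bounds $S^{corr}$ and $S^{noise}$ by $C\lambda^6$ in $\|\cdot\|^*_{m/2;X_1}$. In the same norm $S^{moll}$ is $\lesssim N^\kappa+\ell^{-9}\lesssim\lambda$. The operators $\RR:L^1\to X_1$ and $\RR(-\Delta)^\theta:B^2_{1,\infty}\to X_1$ are bounded, and each time derivative costs at most $\lambda^{5/2}$. So $S^{osc}$ and $S^{lin}$ are bounded by $C\lambda^6$ in $C^1_tX_1$. The total is at most $\lambda^{10}=N^{10/\eps}$ for $N\ge N_*$.

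For $t\le t_*-\ell$ the amplitudes vanish. Hence so do $w$, $z$ and $S'$, and $\ell\le N^{-\kappa}$. The mollifier looks only at the past, and $w\mapsto z$ is causal by Lemma~\ref{lem:relax}, which gives the causality statement. If $t_*=-\infty$, the only explicit dependence on time is through the jets, which are $1$-periodic. This gives the statement on shifts. \qed

\appendix

\section{Proof of Proposition~\ref{prop:uniq}}

For Kraichnan noise,
\[
\langle Au,\varphi\rangle=-\tfrac12\sum_k\langle\PP(\sigma_k\cdot\nabla u),\PP(\sigma_k\cdot\nabla\varphi)\rangle .
\]
This depends on $\sigma$ only through $\sum_k\sigma_k(x)\otimes\sigma_k(y)$, which is a function of $x-y$. So $A$ commutes with translations. Being bounded from $H^1$ to $H^{-1}$, it is a Fourier multiplier with symbol $O(|n|^2)$, and is therefore bounded from $\LL$ to $H^{-2}$.

Now let $u^1,u^2$ be solutions with the same datum, and let $\bar u=u^1-u^2$ and $U_t=e^{-\nu t(-\Delta)^\theta}$. Testing with Fourier modes gives
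\[
\bar u(t)=\int_0^tU_{t-t'}\big[A\bar u-\PP\dvg(\bar u\otimes u^1+u^2\otimes\bar u)\big]dt'+\sum_k\int_0^tU_{t-t'}G_k\bar u\,dB^k .
\]
The operator $G$ is bounded from $\LL$ to $\ell^2(H^{-1})$. By Plancherel's theorem,
\[
\|U_t\PP\dvg F\|_{L^2}\lesssim t^{-\frac5{4\theta}}\|F\|_{L^1},\qquad
\|U_tAf\|_{L^2}\lesssim t^{-\frac1\theta}\|f\|_{L^2},\qquad
\sum_k\|U_tG_kf\|_{L^2}^2\lesssim t^{-\frac1\theta}\|f\|_{L^2}^2 .
\]
Let $\mathfrak t_n=\inf\{t:\|u^1(t)\|_{L^2}+\|u^2(t)\|_{L^2}>n\}$. By weak continuity these are stopping times, and they tend to infinity. The function $\Psi(t)=\E[\|\bar u(t)\|_{L^2}^2\mathbf 1_{t<\mathfrak t_n}]$ is bounded. Since $1/\theta<5/(4\theta)<1$, the Cauchy--Schwarz inequality and It\^o's isometry give
\[
\Psi(t)\le C_{n,T}\int_0^t(t-t')^{-\frac5{4\theta}}\Psi(t')\,dt'\qquad(t\le T).
\]
Iterating this inequality shows that $\Psi=0$. Hence $u^1=u^2$. \qed

\section{Besov estimates}

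\begin{lem}\label{lem:besov}
Let $p\in\{1,2\}$ and $s\in(0,\eps]$. The following hold with constants independent of $N$.
\begin{itemize}
\item[$i$)] If $\mathcal M$ is a Fourier multiplier whose symbol is smooth and homogeneous of degree $r$ away from the origin, then $\wn{\Delta_j\mathcal Mf}_p\lesssim2^{jr}\wn{\Delta_jf}_p$ for $j\ge0$.
\item[$ii$)] $\wn{Gf}_{s-1,p}\lesssim\wn f_{s,p}$ and $\wn{Gf}_{s,p}+\wn{Af}_{s-1,p}\lesssim\wn f_{1+s,p}$.
\end{itemize}
Taking $f$ deterministic and constant in time gives the same bounds in $L^p$ and $B^s_{p,\infty}$.
\end{lem}

\begin{proof}
By Minkowski's inequality and translation invariance, $\wn{\mathsf k*f}_p\le\|\mathsf k\|_{L^1}\wn f_p$ for a deterministic kernel $\mathsf k$. On the range of $\Delta_j$, the multiplier $\mathcal M$ has a kernel with $L^1$ norm $\lesssim2^{jr}$. This proves $i$).

In the same way, $\wn{\Delta_jf(\cdot+y)-\Delta_jf}_p\lesssim\min\{1,2^j|y|\}\wn{\Delta_jf}_p$. Conversely, for $j\ge0$,
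\[
\Delta_jf=\int_{\R^3}2^{3j}\mathsf k_0(2^jy)\big(f(\cdot-y)-f\big)\,dy
\]
with a Schwartz function $\mathsf k_0$. Summing the first bound over $j$, and taking norms in the identity, we get
\begin{equation}\label{eq:diff}
\wn f_{s,p}\simeq\wn f_p+\sup_{y\ne0}|y|^{-s}\wn{f(\cdot+y)-f}_p .
\end{equation}
By \eqref{eq:H}, \eqref{eq:diff} and the Cauchy--Schwarz inequality in $k$, the maps
\[
f\mapsto(f\otimes\sigma_k)_k,\qquad f\mapsto(\sigma_k\cdot f)_k,\qquad(g_k)_k\mapsto\sum_kg_k\otimes\sigma_k
\]
are bounded for $\wn\cdot_{s,p}$, and so are their analogues with $b_k$. Since $\dvg\sigma_k=0$,
\begin{gather*}
G_kf=-\PP(\sigma_k\cdot\nabla f+b_kf)=-\PP(\dvg(f\otimes\sigma_k)+b_kf),\\
Af=-\tfrac12\PP\sum_k\big(\dvg(G_kf\otimes\sigma_k)+b_kG_kf\big).
\end{gather*}
Now $ii$) follows from $i$).
\end{proof}

\end{document}
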